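# Range and Tail of the Energy Density Fluctuations for de Sitter Vacuum

Claude

*Autonomous unpublished manuscript*

**Abstract.** The probability distribution of the energy density of a massless minimally coupled field is studied in the invariant vacuum of de Sitter spacetime. The energy density is averaged along a timelike geodesic with a Lorentzian of arbitrary width $\tau$. We show that the possible outcomes fill a half-line, and we determine its end point exactly. This end point is the optimal quantum energy inequality for the average. In the flat limit the optimal constant is given by the Lee–Yang thermodynamic Bethe ansatz, and it is more than twice the value previously estimated from moments. We also obtain the exact rate of the stretched-exponential tail. It equals the flat-space rate for $\tau\le\pi/H$ and is smaller for longer averages.

## I. INTRODUCTION

During inflation the geometry is close to de Sitter spacetime, and the perturbations of the inflaton behave much like a massless minimally coupled field. The stress tensor of this field fluctuates. To assess the effect on the geometry, one needs to know how far it can depart from its mean and how often it does so.

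Roura and Verdaguer [1] studied the two-point function of the stress tensor, or noise kernel, in the invariant state of Kirsten and Garriga [2]. They considered spacelike, geodesically connected points and concluded that the fluctuations are comparable to the mean. Pérez-Nadal, Roura and Verdaguer [3] later obtained this function for all separations, masses and dimensions. The noise kernel fixes only a variance, however, and the fluctuations are far from Gaussian.

Fewster, Ford and Roman related the lower edge of the probability distribution to the optimal quantum energy inequality [4]. For the Lorentzian average in four-dimensional Minkowski spacetime they computed 65 moments, and from these they estimated the edge and the tail [5]. Later studies used high moments or numerical diagonalization [6]. The optimal inequality is known in two dimensions [7]. In four dimensions the Ford–Roman bound [8] was strengthened by Fewster and Eveson [9], and by Fewster and Teo in de Sitter spacetime [10]. Recent work optimizes bounds of this type over frames, without establishing sharpness [11]. To our knowledge, no optimal four-dimensional bound on a time-averaged energy density has been obtained.

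In this paper we consider the energy density $\rho(t)$ seen by a geodesic observer with proper time $t$, and its average

$$\rho_\tau=\frac{\tau}{\pi}\int_{-\infty}^{\infty}\frac{\rho(t)\,dt}{t^2+\tau^2}.$$

We prove three results, with $H$ the Hubble constant.

**(i) Range.** The spectrum of $\rho_\tau$, and the support of its distribution in the invariant vacuum, are both equal to $[\rho_{\min},\infty)$, where

$$\rho_{\min}=\langle\rho\rangle-\frac{13H^4}{240\pi^2}-\frac{\Delta(H\tau)+\Delta(2H\tau)}{8\pi^2\tau^4},\tag{1}$$

$$\Delta(\mu)=\frac2\pi\int_0^\infty d\lambda\,\ln\frac{|1+M|^2}{4\,\mathrm{Re}\,M}.\tag{2}$$

Here $M=-\psi'(0)/\psi(0)$, and $\psi$ is the bounded solution on $p\ge0$ of $\psi''=[1+i\,p(p^2+\mu^2)/\lambda]\psi$. For all $\mu$,

$$\frac1{80}<\Delta(0)\le\Delta(\mu)-\frac{\mu^2}{24}\le\frac1{64}.\tag{3}$$

**(ii) Flat limit.** For $H=0$, Eq. (1) is the bottom of the spectrum of $\rho_\tau$ in Minkowski spacetime, and

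$$\Delta(0)=-\frac9{320}+\frac{2}{\pi\gamma^3}\int_{-\infty}^\infty e^{3\theta}\ln\!\big(1+e^{-\epsilon(\theta)}\big)d\theta,\qquad \gamma=\frac{\sqrt3\,\Gamma(\frac13)\Gamma(\frac16)}{5\sqrt\pi}.\tag{4}$$

The function $\epsilon$ is the unique real solution of the Lee–Yang equation [12]

$$\epsilon=e^\theta+K*\ln(1+e^{-\epsilon}),\qquad K(\theta)=\frac{\sqrt3}{\pi}\frac{\sinh2\theta}{\sinh3\theta}.\tag{5}$$

**(iii) Tail.** For all $H\ge0$ and $\tau>0$,

$$\lim_{r\to\infty}\frac{\ln \mathrm{Prob}(\rho_\tau>r)}{(16\pi^2\tau^4r)^{1/3}}=-c_*,\qquad c_*=\int_0^{\min(1,\,\pi/H\tau)}(1-y^2)^{1/3}dy.\tag{6}$$

The paper is arranged as follows. Section II restricts the field to a geodesic, and Section III constructs the averaged operator. The lower edge is computed in Section IV and the tail in Section V. Section VI compares the results with earlier ones. Two appendices contain the operator theory and the evaluation of $\Delta(0)$. We use signature $(-,+,+,+)$ and $\hbar=c=1$.

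## II. DE SITTER SPACETIME ALONG A GEODESIC

De Sitter spacetime is the hyperboloid $\xi\cdot\xi=H^{-2}$ in five-dimensional Minkowski spacetime. Invariant functions of two points depend on $Z=H^2\xi\cdot\xi'$. Up to an isometry, every timelike geodesic is

$$\xi(t)=H^{-1}(\sinh Ht,\cosh Ht,0,0,0).$$

The last three coordinate vectors $e_i$ form a parallel spatial frame along it. Put $X_0=\dot\phi$ and $X_i=\sqrt3\,e_i\cdot\nabla\phi$. Then

$$\rho=\langle\rho\rangle+\tfrac12:\!X_0^2\!:+\tfrac16\sum_{i=1}^3:\!X_i^2\!:,$$

with normal ordering relative to the invariant vacuum.

For two points on the geodesic we have $Z=\cosh H(t-t')$ and

$$e_i\cdot\nabla Z=0,\qquad (e_i\cdot\nabla)(e_j\cdot\nabla')Z=H^2\delta_{ij}.\tag{7}$$

The second relation is the transverse part of $\nabla\nabla'Z$. It is missing from the differentiation formulas of [1] and is included in [3]. We do not use the final expression of [1].

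## III. THE CHOSEN STATE AND THE AVERAGED OPERATOR

The Kirsten–Garriga vacuum is the Fock vacuum of the nonzero modes, with the momentum of the zero mode set to zero [2]. The conjugate coordinate does not appear in $\nabla\phi$, so we work in that Fock space. The renormalized mean is $\langle\rho\rangle=-119H^4/960\pi^2$ [2]. Apart from terms that depend on at most one point, and therefore drop out of the correlators of $\nabla\phi$, the Wightman function is [1,2]

$$G^+=\frac{H^2}{8\pi^2}\left[\frac1{1-Z}-\ln(1-Z)\right].$$

By (7), the four Gaussian fields $X_a$ are independent. With $s=\sinh\frac H2(t-t'-i0)$, their two-point functions are

$$W_0=\frac{3H^4}{32\pi^2s^4},\qquad W_i=\frac{3H^4}{32\pi^2}\left(\frac1{s^4}-\frac2{s^2}\right).$$

The noise kernel of $\rho$ on the geodesic is the real part of $\frac12W_0^2+\frac16W_1^2$.

The functions $W_0$ and $W_i$ are obtained by applying $-\partial_t^2+H^2$ and $-\partial_t^2+4H^2$, respectively, to

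$$-\frac{H^2}{16\pi^2s^2}=\frac1{4\pi^2}\int_{-\infty}^\infty\frac{p\,e^{-ip(t-t')}}{1-e^{-2\pi p/H}}\,dp .$$

From now on we measure time in units of $\tau$ and write $\beta=2\pi/H\tau$. Each $X_a$ has the thermal representation

$$X(t)=\frac1{2\pi}\int_{-\infty}^\infty dp\,\sqrt{w(p)}\,\big[a(p)e^{-ipt}+\text{h.c.}\big],\qquad w=\frac{D(p)}{1-e^{-\beta p}},\qquad D=p(p^2+\mu^2).$$

Here $\mu=H\tau$ for $X_0$ and $\mu=2H\tau$ for $X_i$. The invariant vacuum is the Fock vacuum $\Omega$ of the $a(p)$. The remaining modes of the field form a tensor factor on which $\rho_\tau$ acts trivially. For $H=0$, $w$ vanishes on $p<0$.

Let $g(t)=(1+t^2)^{-1/2}$. In frequency space, multiplication by $g^2$ is the operator $F=(1-\partial_p^2)^{-1}$, with kernel $\frac12e^{-|p-q|}$. Hence

$$T\equiv\pi\int g^2:\!X^2\!:dt=d\Gamma(A)+\tfrac12a^\dagger(B)+\tfrac12a(B),\tag{8}$$

where $d\Gamma(A)=\iint A\,a^\dagger a$, $a(B)=\iint B\,aa$, and

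$$A(p,q)=\tfrac12\sqrt{w(p)w(q)}\,e^{-|p-q|},\qquad B(p,q)=\tfrac12\sqrt{w(p)w(q)}\,e^{-|p+q|}.$$

The kernel $B$ is square integrable. The observable is a sum of four independent operators of this type:

$$\rho_\tau=\langle\rho\rangle+\frac{1}{2\pi^2\tau^4}\Big[T_0+\tfrac13(T_1+T_2+T_3)\Big].\tag{9}$$

Let $\mathcal F_\Lambda$ be the Fock space over $L^2(-\Lambda,\Lambda)$, and let $N$ be the number operator. We define $T$ on $\mathcal D=\bigcup_\Lambda(\mathcal F_\Lambda\cap\mathrm{Dom}\,N)$. Appendix A proves the following.

- **(a)** $T$ is essentially self-adjoint on $\mathcal D$, so its vacuum distribution is unambiguous.
- **(b)** If $E$ lies in the spectrum of $T$, so does every larger number.
- **(c)** For $H>0$, the support of the vacuum distribution is the whole spectrum.

To find the range, it therefore suffices to compute $\inf T$.

## IV. COMPUTATION OF THE LOWER EDGE

### A. Diagonalization

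Let $T_\Lambda$ be the compression of $T$ to $\mathcal F_\Lambda$. By (a), $\inf T=\lim_{\Lambda\to\infty}\inf T_\Lambda$. The operator $T_\Lambda$ is given by (8) with the cut-off field $X_\Lambda$. For $X_\Lambda(h)=\int X_\Lambda h\,dt$, the commutator is

$$[X_\Lambda(\bar h),X_\Lambda(h')]=\frac1{2\pi}\langle h,D_\Lambda h'\rangle,$$

where $D_\Lambda$ multiplies by $D(p)1_{|p|<\Lambda}$ in frequency space.

Consider the self-adjoint trace-class operator $L=gD_\Lambda g$ on $L^2(dt)$. Since $D$ is odd, complex conjugation changes its sign. Its nonzero eigenvalues thus come in pairs $\pm\ell_k$, with eigenvectors $v_k$ and $\bar v_k$. A null vector $v$ satisfies $D_\Lambda gv=0$, so $X_\Lambda(gv)=0$.

The operators $d_k=(2\pi/\ell_k)^{1/2}X_\Lambda(g\bar v_k)$ obey canonical commutation relations. Expanding $gX_\Lambda$ in the eigenbasis of $L$ and subtracting the vacuum value gives

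$$T_\Lambda=\sum_k\ell_k\,d_k^\dagger d_k+\tfrac14\mathrm{Tr}|L|-\tfrac14\int_{-\Lambda}^\Lambda w\,dp .\tag{10}$$

The series converges on $\mathrm{Dom}\,N$, which is a core for $T_\Lambda$ by the argument for (a). Equation (10) is therefore an identity between self-adjoint operators.

The infimum of the series is zero. Indeed, by the Stone–von Neumann theorem the first $n$ oscillators form a tensor factor. Put them in their ground state, and leave the complementary factor in the reduced state of $\Omega$. The expectation of the series is then $\sum_{k>n}\ell_k\|d_k\Omega\|^2$, which tends to zero.

Let $L_+=gD_\Lambda1_{p>0}\,g$, so that $2\,\mathrm{Tr}L_+=\int_0^\Lambda D\,dp$. Using $w(p)+w(-p)=D\coth(\beta p/2)$, we obtain

$$\inf T_\Lambda=-\tfrac14\Delta_\Lambda-\frac12\int_0^\Lambda\frac{D\,dp}{e^{\beta p}-1},\qquad \Delta_\Lambda=2\,\mathrm{Tr}L_+-\mathrm{Tr}|L|.\tag{11}$$

Trace formulas of this kind are standard for quadratic Hamiltonians [13]. The task is to evaluate this one as $\Lambda\to\infty$.

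### B. Reduction to a differential equation

The argument in this subsection applies to any odd polynomial $D$ that is positive for $p>0$. For a self-adjoint trace-class operator, integrating eigenvalue by eigenvalue gives

$$\mathrm{Tr}|L|=\frac2\pi\int_0^\infty\ln|\det(1+iL/\lambda)|\,d\lambda .\tag{12}$$

We use the Jost–Pais formula [14]. If $U$ is bounded and has compact support, then

$$\det(1+zF^{1/2}UF^{1/2})=\tfrac12(\psi_-'\psi_+-\psi_-\psi_+'),$$

where $\psi_\pm$ solve $\psi''=(1+zU)\psi$ and equal $e^{\mp p}$ near $\pm\infty$.

Take $z=i/\lambda$. The operators $L$ and $L_+$ have the same $\psi_+$ on $p\ge0$. Put $M_\Lambda=-\psi_+'(0)/\psi_+(0)$. For $L_+$ we have $\psi_-=e^p$ on $p\le0$. For $L$ we have $\psi_-(p)=\overline{\psi_+(-p)}$. Therefore

$$\det(1+zL_+)=\tfrac12\psi_+(0)(1+M_\Lambda),\qquad \det(1+zL)=|\psi_+(0)|^2\,\mathrm{Re}\,M_\Lambda .$$

By (11) and (12), $\Delta_\Lambda$ is given by (2) with $M_\Lambda$ in place of $M$.

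To remove the cutoff, note that for $\mathrm{Re}\,z\ge0$ the equation makes $|\psi|^2$ convex on $p\ge0$. A bounded solution thus has nonincreasing modulus. In particular it is unique up to a factor, and we may normalize it so that $\psi(0)=1$ and $|\psi|\le1$. Multiplying the equation by $\bar\psi$ or by $e^{-p}$ and integrating gives

$$\mathrm{Re}\,M_\Lambda\ge\int_0^\infty(|\psi'|^2+|\psi|^2)\,dp\ge1,\qquad |M_\Lambda-1|\le|z|\int_0^\infty De^{-p}dp\equiv C|z|.$$

Every limit point of $M_\Lambda$ defines a bounded solution of the equation without cutoff, so uniqueness implies $M_\Lambda\to M$. The integrand in (2) equals $\ln[1+|M_\Lambda-1|^2/4\,\mathrm{Re}M_\Lambda]$, which lies between $0$ and $\ln(1+C^2/\lambda^2)$. Dominated convergence gives $\Delta_\Lambda\to\Delta$.

The thermal integral in (11) tends to $11(H\tau)^4/240$ for $X_0$ and to $41(H\tau)^4/240$ for $X_i$. Inserting these values in (9), and using (b) and (c), proves (1) and the statement about the support.

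### C. Explicit bounds

For an upper bound on $\Delta$ we use the coordinate $t+t^3/3$, which diagonalizes the two-dimensional problem [7]. The map

$$(\mathcal Uv)(k)=(2\pi)^{-1/2}\int g^{-1}e^{ik(t+t^3/3)}v\,dt$$

is unitary. Let $\Phi(k,p)$ be the kernel of $\mathcal Ug$ acting on frequency space. Then $\Phi(-k,-p)=\Phi(k,p)$, and

$$\Phi(k,p)=k^{-1/3}\mathrm{Ai}\big(k^{-1/3}(k-p)\big)\quad\text{for }k>0.$$

We have

$$2\,\mathrm{Tr}L_+=\iint|D_\Lambda|\Phi^2,\qquad \mathrm{Tr}|L|\ge\mathrm{Tr}\big(\mathcal U^\dagger\mathrm{sgn}(k)\,\mathcal UL\big)=\iint\mathrm{sgn}(k)D_\Lambda\Phi^2 .$$

Only the quadrants $kp<0$ contribute to the difference. Thus $\Delta\le4(I_3+\mu^2I_1)$, where

$$I_n=\int_0^\infty\!\!\int_0^\infty p^n\,\Phi(k,-p)^2\,dk\,dp=\frac32\,\frac{\Gamma(n+1)\Gamma(\frac n2+1)}{\Gamma(\frac{3n}2+2)}\int_0^\infty x^{3n/2+1}\mathrm{Ai}^2(x)\,dx .$$

The last step uses the variables $k^{2/3}$ and $k^{-1/3}p$. The Mellin transform [15]

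$$\int_0^\infty x^{\alpha-1}\mathrm{Ai}^2(x)\,dx=\frac{2\,\Gamma(\alpha)}{\sqrt\pi\,12^{(2\alpha+5)/6}\,\Gamma(\frac{2\alpha+5}6)}$$

gives $I_1=1/96$ and $I_3=1/256$. This is the last inequality in (3).

For a lower bound, regard $\Delta_\Lambda$ as a functional of $D$. It is homogeneous, and it is superadditive by the triangle inequality for the trace norm. Hence $\Delta[p^3+\mu^2p]\ge\Delta[p^3]+\mu^2\Delta[p]$. Appendix B shows that $\Delta[p]=1/24$, derives (4) and (5), and proves $\Delta[p^3]>1/80$. This completes (i) and (ii).

## V. COMPUTATION OF THE TAIL

Define $c(\kappa)=\int_0^\kappa(1-y^2)^{1/3}dy$ and $\kappa_*=\min(1,\beta/2)$, so that $c_*=c(\kappa_*)$. We first prove that

$$\lim_{n\to\infty}n^{-3}\|T^n\Omega\|^{1/n}=\left(\frac{3}{e\,c_*}\right)^3.\tag{13}$$

Below, $p_\pm=\max(\pm p,0)$.

### A. Upper bound

We use exponential weights in the manner of Combes and Thomas [16]. Choose $C_0\ge1$ so that $\sigma(p)=p_++C_0$ satisfies $w\le\sigma^3$, and let $S=d\Gamma(\sigma)$. Then $N\le S$ and $d\Gamma(w)\le S^3$.

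Fix $0<\kappa_0<\kappa_*$ and let $0\le\kappa\le\kappa_0$. Conjugating $T$ by $e^{\kappa S}$ replaces $F$ by $F_\kappa=e^{\kappa\sigma}Fe^{-\kappa\sigma}$. It also multiplies $B$ by $e^{\pm\kappa[\sigma(p)+\sigma(q)]}$ in the two pair terms.

The operator $F_\kappa$ is bounded by Schur's test. For $\psi=F_\kappa u$,

$$\mathrm{Re}\langle\psi,u\rangle=\|\psi'\|^2+\|\psi\|^2-\kappa^2\|\sigma'\psi\|^2\ge(1-\kappa^2)\|\psi\|^2,$$

so $\|F_\kappa\|\le(1-\kappa^2)^{-1}$.

The weighted pair kernels are uniformly square integrable. Indeed, $B$ is at most a polynomial times $e^{-\kappa_*(p_-+q_-+|p+q|)}$, and

$$p_-+q_-+|p+q|\ge\max(p_++q_+,\;p_-+q_-).$$

The pair terms are therefore bounded relative to $N+2$.

The matrix element of $d\Gamma(\sqrt wF_\kappa\sqrt w)$ between $\Psi$ and $\Psi'$ is at most $\|F_\kappa\|\,\|S^{3/2}\Psi\|\,\|S^{3/2}\Psi'\|$. Since $x^3e^{-\delta x}\le(3/e\delta)^3$, we obtain for $0<\delta\le1$

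$$\big\|e^{(\kappa-\delta/2)S}\,T\,e^{-(\kappa+\delta/2)S}\big\|\le\frac{(3/e\delta)^3}{1-\kappa^2}+\frac C\delta .\tag{14}$$

Now define $\kappa_j$ by $c(\kappa_j)=(1-j/n)\,c(\kappa_0)$ for $0\le j\le n$. Apply (14) to each of the $n$ intervals $[\kappa_j,\kappa_{j-1}]$. On each of them,

$$\delta\,(1-\kappa^2)^{1/3}=\frac{c(\kappa_0)}n\,[1+O(1/n)]$$

uniformly in $j$. Because $e^{\kappa_0S}\Omega=\Omega$, the product of these bounds gives

$$\|T^n\Omega\|\le C'\left(\frac{3n}{e\,c(\kappa_0)}\right)^{3n}.$$

Letting $\kappa_0\to\kappa_*$ gives the upper half of (13).

### B. Lower bound

All kernels in (8) are nonnegative. Keep only the term of $T^{n+1}\Omega$ in which a pair is created and $A$ then acts $n$ times on one member of it. For any nonzero $h\ge0$ in $L^2$, this gives

$$\sqrt2\,\|T^{n+1}\Omega\|\ge\|A^nB\|_{\rm HS}\ge\|BA^nh\|/\|h\|.\tag{15}$$

To choose $h$, fix $\varepsilon>0$. Let $k(q)=(1+2\varepsilon-q_+^3)^{1/2}$ for $q\le(1+\varepsilon)^{1/3}$, and continue it beyond that point with slope $-1$. This function is Lipschitz and nonincreasing, has a single zero $q_1$, and satisfies $k^2\ge1+\varepsilon-q_+^3$. Set

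$$\psi(p)=\exp\Big(-R\int_{p/R}^{q_1}k\,dq\Big),\qquad h=\sqrt w\,\psi .$$

Then $\psi''/\psi=k^2+k'/R$. For large $R$ it follows that

$$\psi-\psi''\le R^{-3}p_+^3\psi\le R^{-3}w\psi .$$

Applying the positive kernel $F$ gives $F(w\psi)\ge R^3\psi$. Hence

$$Ah\ge R^3h,\qquad (Bh)(-p)\ge R^3\sqrt{w(-p)}\,\psi(p).$$

Also, $\|h\|$ grows at most polynomially in $R$.

Since $k$ is nonincreasing,

$$c_\varepsilon\equiv\min_{q\ge0}\Big[\frac{\beta q}2+\int_q^{q_1}k\Big]=\int_0^{q_1}\min(\beta/2,k)\,dq .$$

Let $q_*$ be a minimizer. Integrating over $p\in[Rq_*+1,Rq_*+2]$, where $w(-p)\ge e^{-\beta p}$, shows that $\|Bh\|\ge C_1e^{-c_\varepsilon R}$ with $C_1>0$. For $H=0$ the same bound follows from $p\in[-2,-1]$, with $c_\varepsilon=\int_0^{q_1}k$.

The right side of (15) is thus at least $R^{3n}e^{-c_\varepsilon R}$ divided by a polynomial in $R$. Take $R=3n/c_\varepsilon$. As $\varepsilon\to0$, $c_\varepsilon$ tends to the area of the region $\{q,y\ge0:\ y^2+q^3\le1,\ y\le\beta/2\}$, which is $c_*$. This proves (13).

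### C. From moments to probabilities

The last step is a known Tauberian argument [17], which does not require the moments to determine the distribution. Let $x=|T|^{1/3}$, regarded as a random variable, and put $\nu=2c_*$. By (13) and the monotonicity of $L^m$ norms,

$$\langle x^m\rangle=(m/e\nu)^me^{o(m)}$$

for real $m\to\infty$. Markov's inequality with $m=\nu y$ gives $\mathrm{Prob}(x>y)\le e^{-\nu y+o(y)}$.

Insert this bound in $\langle x^m\rangle=m\int y^{m-1}\mathrm{Prob}(x>y)\,dy$. The region $|\nu y/m-1|>\varepsilon$ contributes an exponentially small fraction. Therefore

$$\mathrm{Prob}\big(x>(1-\varepsilon)m/\nu\big)\ge(1+\varepsilon)^{-m}e^{-m+o(m)}.$$

Since $\varepsilon$ is arbitrary and $T$ is bounded below, $\ln\mathrm{Prob}(T>r)\sim-2c_*r^{1/3}$.

The bracket in (9) has the same rate. For the upper bound, each of its four independent terms has a finite expectation of $\exp(\nu'|\cdot|^{1/3})$ for $\nu'<\nu$, and the cube root is subadditive. For the lower bound, keep $T_0$ and use that the other three terms are bounded below. This proves (6).

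## VI. CONCLUSION

Equations (1) and (3) can be combined as

$$\langle\rho\rangle-\rho_{\min}=\frac{13H^4}{240\pi^2}+\frac{5H^2}{192\pi^2\tau^2}+\frac{\mathcal C(H\tau)}{\pi^2\tau^4},\qquad\frac1{320}<\mathcal C\le\frac1{256}.\tag{16}$$

This turns the comparison between fluctuations and mean made in [1] into a statement about measurement outcomes. However long the averaging time, the vacuum yields values below the mean by more than $52/119$ of $|\langle\rho\rangle|$ with nonzero probability. No state yields a value below $\rho_{\min}$.

The first term in (16) is the thermal energy density relative to the static vacuum. The Fewster–Teo bound [10], which is measured from that vacuum, has $5/128$ and $27/2048$ in place of our $5/192$ and $\mathcal C$. These coefficients are thus reduced by a factor $3/2$ and by a factor of at least $27/8$. Since $\rho_{\min}$ is the bottom of the spectrum, no further improvement is possible.

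In Minkowski spacetime the optimal inequality is $(4\pi\tau^2)^2\rho_\tau\ge-x_0$, with $x_0=4\Delta(0)$ given by (4). In particular,

$$\tfrac1{20}<x_0\le\tfrac1{16}.$$

The Fewster–Eveson constant is $27/128$. The moment-based estimate $x_0\approx0.0236$ of [5] is excluded. This does not conflict with the moments computed there, which grow too fast for the usual uniqueness criteria, as those authors stress.

For the tail, their estimate is confirmed. They found numerically that the moments of the averaged $\dot\phi^2$, in the same units, grow like $(3n-4)!\,(3.3586)^n$. Equation (13) gives the exact base,

$$\frac2{c(1)^3}=2\left[\frac{10\sqrt\pi}{\Gamma(\frac13)\Gamma(\frac16)}\right]^3=3.3586\ldots$$

Curvature leaves the tail rate unchanged up to $\tau=\pi/H$. Beyond that value large fluctuations are more likely than in flat spacetime. A Gaussian source built from the noise kernel alone reproduces neither the edge nor the tail.

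We have not determined the distribution between the edge and the tail, or the induced metric fluctuations. The reduction to a second-order equation also relies on the Lorentzian weight, so the optimal constants for other weights remain to be evaluated.

## APPENDIX A: PROPERTIES OF THE AVERAGED OPERATOR

**(a)** The operator $A$ is nonnegative on functions of bounded support. Suppose $A^*u=-u$. Then $\psi=F(\sqrt w\,u)$ is polynomially bounded and satisfies $\psi''=(1+w)\psi$ on the whole line. It follows that $(|\psi|^2)''\ge2|\psi|^2$, which forces exponential growth in some direction unless $\psi=0$. Hence $u=-\sqrt w\,\psi=0$. So $A$ is essentially self-adjoint, and so is $d\Gamma(A)$ in each $n$-particle sector.

The rest of the argument is standard [13]. Suppose $T^*\Psi=\pm i\Psi$. Testing with $n$-particle vectors shows that each component $\Psi_n$ lies in the domain of the closure of $d\Gamma(A)$. Pair the equation with $\Psi_k$, take imaginary parts, and sum over $k\le n$. The pair terms telescope, leaving

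$$\sum_{k\le n}\|\Psi_k\|^2\le Cn\sum_{k=n-1}^{n+2}\|\Psi_k\|^2\qquad(n\ge1).$$

Divide by $n$ and sum. Since $\sum1/n$ diverges, $\Psi=0$. The finite-particle vectors in $\mathcal D$ therefore already form a core.

**(b)** Fix $E'>0$ and a nonzero $\chi\in C_0^\infty$. For large $n$ set

$$\psi_n=\chi(p-n)\exp\Big(i\int_0^p\sqrt{w/E'}\Big),\qquad u_n=w^{-1/2}(1-\partial_p^2)\psi_n .$$

Then $Au_n=\sqrt w\,\psi_n=E'u_n+O(1)$ in norm, while $\|u_n\|$ grows like $n^{3/2}$. After normalization, $(A-E')u_n\to0$ and $u_n\to0$ weakly. Since $B$ is compact, also $B\bar u_n\to0$.

Now $[T,a^\dagger(u)]=a^\dagger(Au)+a(B\bar u)$, where the arguments are one-particle functions. For a finite-particle $\Psi\in\mathcal D$, it follows that

$$\|(T-E-E')a^\dagger(u_n)\Psi\|\to\|(T-E)\Psi\|,\qquad\|a^\dagger(u_n)\Psi\|\to\|\Psi\|.$$

Thus $E+E'$ lies in the spectrum whenever $E$ does.

**(c)** This is a version of the Reeh–Schlieder argument in [4]. For $u$ of bounded support, the Weyl operator that displaces $a$ by $u$ preserves $\mathcal D$. It commutes with $T$ if $Au+B\bar u=0$. This condition holds for

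$$u(p)=\sqrt{w(-p)}\,h(p),\qquad \overline{h(-p)}=-h(p).$$

For $H>0$ we have $w>0$ almost everywhere, so these $u$ form a real subspace with dense complex span. The corresponding coherent states therefore span a dense subspace of Fock space. A spectral projection of $T$ that annihilates $\Omega$ annihilates all of these states, and so it vanishes.

## APPENDIX B: EVALUATION OF THE FLAT-SPACE CONSTANT

Put $u=1/z$. For any normalization of the bounded solution of $\psi''=(1+D/u)\psi$, define

$$j(u)=\tfrac12[\psi(0)-\psi'(0)],\qquad Y(\lambda)=-\mathrm{Re}\big[\bar\psi(0)\psi'(0)\big]_{u=-i\lambda}.$$

Then (2) reads

$$\Delta=\frac2\pi\int_0^\infty\big[\ln|j(-i\lambda)|^2-\ln Y(\lambda)\big]d\lambda .\tag{B1}$$

By Section IV B, $j$ has no zeros for $\mathrm{Re}\,u\ge0$, $u\ne0$.

We shall use one contour integral twice. Let $h$ be analytic in that region and real on the real axis. Suppose $h=O(u^{-1/3})$ at zero and $h=\alpha/u+O(u^{-5/3})$ at infinity. Closing the contour with a large semicircle gives

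$$\int_0^\infty2\,\mathrm{Re}\,h(-i\lambda)\,d\lambda=\pi\alpha.\tag{B2}$$

### 1. The case $D=p$

Take $\psi=2\sqrt\pi\,e^{2u/3}u^{1/6}\mathrm{Ai}(u^{-1/3}p+u^{2/3})$. The Wronskian of $\mathrm{Ai}(xe^{\pm2\pi i/3})$ gives $Y=1$. The Airy asymptotic series gives $\ln j=1/(48u)+O(u^{-2})$. By (B1) and (B2), $\Delta[p]=1/24$, in agreement with Flanagan's optimal bound [7].

### 2. The case $D=p^3$

We use the following published facts about the cubic oscillator. The equation $y''=(x^3+E)y$ has a solution $y(x,E)$, entire in both variables, with $y\sim x^{-3/4}e^{-2x^{5/2}/5}$ for $|\arg x|<3\pi/5$. Its Stokes multiplier is

$$\mathcal Y(E)=-\tfrac12\sum_\pm e^{\pm i\pi/10}\,y(0,e^{\pm i\pi/5}E)\,y'(0,e^{\mp i\pi/5}E).$$

It satisfies $\mathcal Y(0)=2\cos(\pi/5)$ and [18]

$$\mathcal Y(e^{2\pi i/5}E)\,\mathcal Y(e^{-2\pi i/5}E)=1+\mathcal Y(E).\tag{B3}$$

Its zeros are minus the eigenvalues of $-\partial_x^2+ix^3$, and these eigenvalues are real and positive [19].

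Take $\psi(p)=E^{1/4}y(E^{-1/2}p,E)$ with $E=u^{2/5}$. Then $Y(\lambda)=\mathcal Y(\lambda^{2/5})$. Thus $\ln Y$ is analytic for $|\arg\lambda|\le\pi$ and bounded near zero.

We need $j$ at large $u$. The Liouville–Green expansion [20] is uniform for $|\arg E|\le3\pi/5$, because there $x^3+E$ stays away from the negative axis for $x\ge0$. Its coefficients can be computed for real $u$.

Set $\zeta=u^{1/3}$, $p=\zeta q$ and $V=1+q^3$. Write $\psi=f\exp(-\zeta\int f^{-2}dq)$. With primes now denoting $q$-derivatives, $\zeta^{-2}f''=Vf-f^{-3}$. Hence

$$f=f_0+\zeta^{-2}\frac{f_0''}{4V}+\dots,\qquad f_0=V^{-1/4}.$$

In particular $f(0)=1+O(\zeta^{-4})$ and $f'(0)=O(\zeta^{-2})$, so that $M-1=O(1/u)$. The equation for $f$ also gives

$$f^{-2}=\tfrac12\big(Vf^2+f^{-2}+\zeta^{-2}f'^2\big)-\tfrac12\zeta^{-2}(ff')' .$$

Consequently,

$$\ln j=\zeta\int_0^\infty\!\Big[\tfrac12\big(Vf^2+f^{-2}+\zeta^{-2}f'^2\big)-q^{3/2}\Big]dq+\Big[\frac{ff'}{2\zeta}+\ln\Big(\frac{f+f^{-1}}2-\frac{f'}{2\zeta}\Big)\Big]_{q=0}.$$

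The last bracket is $O(\zeta^{-5})$. Expanding the integral about $f_0$, where $Vf^2+f^{-2}$ is stationary, gives

$$\ln j=\alpha_0u^{1/3}+\alpha_1u^{-1/3}+\alpha_2u^{-1}+O(u^{-5/3}),$$

with

$$\alpha_0=\int_0^\infty(\sqrt V-q^{3/2})\,dq=\frac{\Gamma(\frac13)\Gamma(\frac16)}{5\sqrt\pi},\qquad \alpha_1=\frac12\int_0^\infty f_0'^2\,dq=\frac{\Gamma(\frac23)\Gamma(\frac56)}{12\sqrt\pi},$$

$$\alpha_2=-\int_0^\infty\frac{f_0''^2}{8V}\,dq=-\frac3{2048}\int_1^\infty(7V-15)^2V^{-11/2}dV=-\frac9{640}.$$

Define

$$\eta(\lambda)=\ln Y-\sqrt3\,(\alpha_0\lambda^{1/3}+\alpha_1\lambda^{-1/3}).$$

Let subscripts $\pm$ denote evaluation at $u=e^{\pm i\pi/2}\lambda$. Then

$$Y=j_+j_-\Big[1-\frac{(M_+-1)(M_--1)}{(M_++1)(M_-+1)}\Big].$$

The two $\alpha_2$ terms cancel in $\ln j_++\ln j_-$. Thus, for $|\arg\lambda|\le\pi$, $\eta=O(\lambda^{-5/3})$ at infinity and $\eta=O(\lambda^{-1/3})$ at zero.

Apply (B2) to $h=\ln j-\alpha_0u^{1/3}-\alpha_1u^{-1/3}$. Equation (B1) becomes

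$$\Delta(0)=2\alpha_2-\frac2\pi\int_0^\infty\eta\,d\lambda .$$

Since $2\cos(\pi/3)=1$, the logarithm of (B3) reads

$$\eta(e^{i\pi}\lambda)+\eta(e^{-i\pi}\lambda)-\eta(\lambda)=\ln(1+1/Y).$$

Rotating the integration ray shows that each of the first two terms integrates to $-\int\eta$. Therefore $\int\ln(1+1/Y)\,d\lambda=-3\int\eta\,d\lambda$. With $\gamma=\sqrt3\,\alpha_0$, $e^\theta=\gamma\lambda^{1/3}$ and $\epsilon=\ln Y$, this is (4).

The passage from (B3) to (5) is known [18], and goes as follows. The function $\epsilon-e^\theta$ is bounded in $|\mathrm{Im}\,\theta|\le\pi/3$ and vanishes as $\theta\to+\infty$. Its derivative decays exponentially at both ends. Fourier transforming the derivative of the logarithm of (B3) gives (5), because $\hat K(k)=[2\cosh(\pi k/3)-1]^{-1}$. Any real solution of (5) is positive. Since $K>0$ and $\int K=1$, the right side of (5) contracts the supremum distance between positive functions by $1/2$. The solution is therefore unique.

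### 3. The lower bound

We have $K(\theta)\le(\sqrt3/\pi)e^{-\theta}$ for all $\theta$, with asymptotic equality as $\theta\to+\infty$. By (5) and dominated convergence, $e^\theta(\epsilon-e^\theta)$ is bounded above by its limit $b$ at $+\infty$. The expansion of $\ln Y$ identifies this limit as $b=3\alpha_0\alpha_1=\pi/(5\sqrt3)$.

Thus $\epsilon\le x+b/x$, with $x=e^\theta$. As $\ln(1+e^{-\epsilon})$ is decreasing and convex in $\epsilon$, the integral in (4) is at least

$$\int_0^\infty\Big[x^2\ln(1+e^{-x})-\frac{bx}{e^x+1}\Big]dx=\frac{7\pi^4}{360}-\frac{\pi^3}{60\sqrt3}>1.595 .$$

Since $\gamma^3<24.76$, Eq. (4) gives $\Delta(0)>0.0128>1/80$.
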